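\documentclass[12pt]{amsart}

\usepackage{amsthm, amssymb, amsmath}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Carleson's interpolation theorem in several variables]
{Carleson's Interpolation Theorem Fails on the Polydisk and the Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  Carleson proved that a sequence in the disk is interpolating for the
  bounded holomorphic functions as soon as each of its points can be
  separated from all the others by a function of controlled norm.  We
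  show that this fails on the polydisk, on the ball, and on every
  bounded convex domain and every bounded $C^2$ domain of dimension at
  least two.  It fails even when the norms of the separating functions
  tend to one.
\end{abstract}

\maketitle

\section{Introduction}

Suppose a holomorphic function $f:\D\to\D$ vanishes at every point of
a set $S$ except $\lambda$.  Repeated use of the Schwarz lemma gives
the sharp bound
\begin{equation}
  |f(\lambda)|\leq \prod_{\mu\in S\setminus\{\lambda\}}
  \left|\frac{\lambda-\mu}{1-\bar{\mu}\lambda}\right|.
\label{product}
\end{equation}
Carleson's interpolation theorem \cite{Ca} says that this is the only
obstruction to bounded interpolation: if these products are bounded
away from zero, then every bounded function on $S$ extends to a bounded
holomorphic function on $\D$.  Both the hypothesis and the conclusion
make sense on any domain $\Omega\subset\C^n$.  We write $\|f\|$ for the
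norm of $H^\infty(\Omega)$.

\begin{definition}
  For $S\subset\Omega$ and $\lambda\in S$, put
  \[
  \delta(\lambda,S)=\sup\{|f(\lambda)|:\ \|f\|\leq 1,\ f=0 \text{ on }
  S\setminus\{\lambda\}\}.
  \]
  The set $S$ is \emph{strongly separated} if
  $\inf_\lambda\delta(\lambda,S)>0$.  Let $K(S)=K_\Omega(S)$ be the
  least $K\leq\infty$ such that every function $S\to\overline{\D}$ has
  a holomorphic extension of norm at most $K$.  The set $S$ is
  \emph{interpolating} if $K(S)<\infty$.
\end{definition}

By the open mapping theorem, $S$ is interpolating exactly when
$H^\infty(\Omega)|_S=\ell^\infty(S)$.  Interpolating sets are strongly
separated, since $\delta(\lambda,S)\geq 1/K(S)$.  Does the converse
hold in several variables?

There are several results in this direction.  Berndtsson \cite{Be} on
the ball, and Berndtsson, Chang and Lin \cite{BCL} on the polydisk,
proved that a lower bound on the products of pseudo-hyperbolic
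distances, as in (\ref{product}), is sufficient for interpolation but
not necessary.  Agler and McCarthy \cite{AM} used Pick interpolation on
the bidisk to describe interpolating sequences and strongly separated
sequences by positivity conditions, and asked whether the two classes
coincide.  Amar \cite{Am}, who calls strongly separated sequences
\emph{dual bounded}, proved that on the ball they are interpolating for
every Hardy space $H^p$ with $1\leq p<\infty$.  As far as we know, the
question for $H^\infty$ has remained open on both domains.  Our main
theorem answers it.

\begin{theorem}
  Let $n\geq 2$, and let $\Omega\subset\C^n$ be a bounded domain which
  is convex or has $C^2$ boundary.  Then $\Omega$ contains a strongly
  separated sequence $S=\{\lambda_j\}$ which is not interpolating.  It
  can be chosen so that $\delta(\lambda_j,S)\geq 1/2$ for all $j$ and
  \[
  \lim_{j\to\infty}\delta(\lambda_j,S)=1.
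  \]
\label{thm1}
\end{theorem}

One might try to repair Carleson's theorem by strengthening the
hypothesis.  Strong separation amounts to the inclusion
$\ell^1(S)\subset H^\infty(\Omega)|_S$.  The inclusion
$c_0(S)\subset H^\infty(\Omega)|_S$ does imply that $S$ is
interpolating, by the closed graph theorem and normal families.  The
next theorem shows that no prescribed rate of decay can take the place
of $c_0$.

\begin{theorem}
  Let $\theta_k$ be positive numbers decreasing to zero.  The sequence
  in Theorem \ref{thm1} can be chosen so that every
  $a:S\to\overline{\D}$ satisfying
  \[
  \#\{\lambda\in S: |a(\lambda)|>\theta_k\}\leq k \qquad (k=1,2,\dots)
  \]
  has a bounded holomorphic extension.  In particular, a sequence which
  is not interpolating can satisfy
  $\ell^p(S)\subset H^\infty(\Omega)|_S$ for every $p<\infty$.
\label{thm2}
\end{theorem}

Another possible repair is to add the Carleson measure condition, which
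is necessary for interpolation (see \cite{Va}, \cite{BCL}).  On the
ball this cannot help, in view of Amar's theorem.  It does not help on
the polydisk either.  For $\lambda\in\D^n$, let $d_\lambda$ be the
product of the numbers $1-|\zeta|^2$ over the coordinates $\zeta$ of
$\lambda$.

\begin{theorem}
  For $\Omega=\D^n$, the sequence in Theorem \ref{thm1} can be chosen
  so that, for every $1\leq p<\infty$,
  \[
  H^p(\D^n)|_S=\Big\{a: \sum_{\lambda\in S} d_\lambda
  |a(\lambda)|^p<\infty\Big\}.
  \]
\label{thm3}
\end{theorem}

The proofs begin with the infinitesimal Schwarz lemma.  On the polydisk
this is the inequality
\[
\sum_{i=1}^n (1-|z_i|^2)\left|\frac{\partial f}{\partial z_i}\right|
\leq 1-|f(z)|^2,
\]
whose cases of equality were studied by Knese \cite{Kn}.  Up to a
factor of two, the left side is the norm of $df$ dual to the norm
$\max_i |v_i|/(1-|z_i|)$ on tangent vectors.  We apply this norm, and
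its analogue on a convex domain, to the difference of two points.

\begin{definition}
  For a convex domain $\Omega$, a point $\lambda\in\Omega$ and
  $v\in\C^n$, let
  \[
  \|v\|_\lambda=\inf\{1/r:\ \lambda+\xi v\in\Omega
  \text{ whenever } |\xi|<r\}.
  \]
  A set $S\subset\Omega$ is \emph{$R$-sparse} if
  $\|\mu-\lambda\|_\lambda>R$ for every ordered pair of distinct points
  $\lambda,\mu\in S$.
\end{definition}

In the disk, a sufficiently sparse set is separated and sits over
disjoint boundary arcs, so it is interpolating with an absolute
constant.  The source of all our examples is that this breaks down in
dimension two.

\begin{theorem}
  Let $\Omega\subset\C^n$ be a bounded convex domain, $n\geq 2$.  For
  all $R$ and $A$ there is a finite $R$-sparse set $E\subset\Omega$
  with $K(E)>A$.
\label{thm4}
\end{theorem}

In the model for the bidisk, the points lie on balanced disks (in the
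sense of \cite{Kn}) which accumulate on a Cantor set of balanced disks.
A bounded function has finite Littlewood--Paley energy on each disk of
the Cantor family.  But the family is a set of uniqueness, so
oscillation at our points uses a fixed amount of this energy at every
scale.  The use of one-variable boundary theory on such a thin part of
the boundary is in the spirit of Nagel and Rudin \cite{NR}.  We reach
general convex domains by affine rescaling, a method due to Frankel
\cite{Fr}.

Section 2 proves Theorem \ref{thm4}.  In Section 3 we show that a
minimal sparse set with $K(E)>A$ is strongly separated, and deduce
Theorems \ref{thm1} and \ref{thm2}.  Section 4 proves Theorem
\ref{thm3}.  Section 5 gives an explicit example of a different kind on
the bidisk, and some questions.

\section{Proof of Theorem \ref{thm4}}

Let $\HH$ be the upper half plane.  Let $\mathcal{C}$ be the
middle-thirds Cantor set in $[-1/2,1/2]$, with its standard probability
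measure $\nu$.  The letters $I,J$ denote the closed intervals which
occur in the construction of $\mathcal{C}$.  An interval $I$ of
generation $l\geq 0$ has length $t_I=3^{-l}$ and measure
$\nu(I)=2^{-l}$.  Its midpoint $m_I$ satisfies
\begin{equation}
  |m_J-m_I|\geq t_I/6 \qquad \text{for all } J\neq I.
\label{gap}
\end{equation}
Define
\begin{align*}
U&=\{(\zeta,\omega)\in\C^2: |\omega|<1,\ \Im\zeta>3|\omega|\},\\
Q&=\{\zeta: 0\leq\Re\zeta\leq 1,\ 2\leq\Im\zeta\leq 3\}.
\end{align*}
Then $U$ is a convex domain containing $\HH\times\{0\}$ and the compact
set $Q\times\mathcal{C}$.  We write $d\sigma$ for area measure.

\begin{lemma}
  Given $\tau,A>0$, there is $c>0$ with the following property.  If $G$
  is holomorphic on $U$, $|G|\leq A$, and
  $|G(1+i\tau,0)-G(i\tau,0)|=2$, then
  \[
  \int_{\mathcal{C}}\int_Q |\partial_\zeta G(\zeta,\omega)|^2
  \,d\sigma(\zeta)\,d\nu(\omega)\geq c.
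  \]
\label{energy}
\end{lemma}

\begin{proof}
  If not, Montel's theorem gives such a $G$ for which the integral is
  zero.  For $\zeta\in Q$, the function
  $\omega\mapsto\partial_\zeta G(\zeta,\omega)$ is holomorphic on
  $|\omega|<2/3$ and vanishes on $\mathcal{C}$, so it vanishes
  identically.  Hence $\partial_\zeta G=0$ on an open set, and so on
  $U$.  Then $G(\cdot,0)$ is constant, a contradiction.
\end{proof}

For a convex function $F$ on a convex domain $D\subset\C$, let
\[
\Omega_F=\{(z,w): w\in D,\ \Im z>F(w)\}.
\]
Assume $D\supset\{|w|\leq 3\}$.  For $s\in[-1/2,1/2]$ and
$0<t\leq 2$, put
\[
h(s,t)=\frac{1}{2\pi}\int_0^{2\pi}F(s+te^{i\vartheta})\,d\vartheta-F(s).
\]
This is a nonnegative convex function of $t$ which tends to zero with
$t$, so $h(s,t)/t$ is nondecreasing.  Let $\ell$ be a real affine
function supporting $F$ at $s$.  Then $F-\ell$ is nonnegative and
subharmonic, with mean $h(s,t)$ on the circle $|w-s|=t$.  The Poisson
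inequality gives
\begin{equation}
  0\leq F(w)-\ell(w)\leq 3h(s,t) \qquad \text{for } |w-s|\leq t/2.
\label{poisson}
\end{equation}

\begin{prop}
  Suppose there is a constant $C_0$ such that
  \begin{equation}
    0<h(s,2t)\leq C_0\,h(s,t) \qquad
    (s\in[-1/2,1/2],\ 0<t\leq 1).
  \label{doubling}
  \end{equation}
  Put $h_I=h(m_I,2t_I)$.  For $\tau>0$, let $S_\tau\subset\Omega_F$
  consist of the points
  \[
  \lambda_{I,k}=\big(iF(m_I)+h_I(k+i\tau),\ m_I\big),
  \]
  where $I$ runs over all intervals and $k\in\mathbb{Z}$.  Then:
  \begin{enumerate}
  \item For each $R$, the set $S_\tau$ is $R$-sparse if $\tau$ is small
    enough.
  \item For no $\tau>0$ is there $g\in H^\infty(\Omega_F)$ with
    $g(\lambda_{I,k})=(-1)^k$ for all $I$ and $k$.
  \end{enumerate}
\label{cantor}
\end{prop}

\begin{proof}
  (1) We may assume $R\geq 1$.  Put $r=1/(2R)$ and choose $N$ with
  $2^N\geq 12/r$.  Let $\lambda=\lambda_{I,k}$ and $\mu=\lambda_{J,k'}$
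  be distinct, and suppose the disk
  $\{\lambda+\xi(\mu-\lambda):|\xi|\leq r\}$ lies in $\Omega_F$.  If
  $J=I$, this forces $r\leq\tau$.  If $J\neq I$, then by (\ref{gap})
  the disk contains a concentric disk whose projection to the $w$-plane
  has radius $rt_I/6$.  Averaging $\Im z>F(w)$ over the boundary of
  that disk gives
  \[
  \tau h_I\geq h(m_I,rt_I/6)\geq C_0^{-N}h_I.
  \]
  Both cases are impossible when $\tau<\min(r,C_0^{-N})$, and then
  $\|\mu-\lambda\|_\lambda\geq 2R$.

  (2) Suppose $g$ exists, and let $A=\|g\|$.  Let $\ell_I$ support $F$
  at $m_I$, and let $L_I$ be the complex affine function with
  $\Im L_I=\ell_I$ and $L_I(m_I)=iF(m_I)$.  By (\ref{poisson}) and
  convexity,
  \begin{equation}
    0\leq (F-\ell_I)(m_I+t_I\omega)\leq 3h_I|\omega|
    \qquad (|\omega|\leq 1).
  \label{cone}
  \end{equation}
  Therefore the affine map
  \[
  \Phi_{I,k}(\zeta,\omega)=
  \big(L_I(m_I+t_I\omega)+h_I(k+\zeta),\ m_I+t_I\omega\big)
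  \]
  sends $U$ into $\Omega_F$.  It takes $(i\tau,0)$ and $(1+i\tau,0)$ to
  $\lambda_{I,k}$ and $\lambda_{I,k+1}$.  So Lemma \ref{energy} applies
  to every $g\circ\Phi_{I,k}$, with the same constant $c$.

  For $s\in I$, let $Q_{I,k}(s)$ be the square $L_I(s)+h_I(k+Q)$.  By
  (\ref{cone}), the height $y=\Im z-F(s)$ of a point $z$ of this square
  satisfies
  \begin{equation}
    h_I/2\leq y\leq 3h_I.
  \label{height}
  \end{equation}
  The substitution $s=m_I+t_I\omega$ carries $\nu$ to
  $\nu|_I/\nu(I)$.  Thus the lemma yields
  \[
  \int_I\int_{Q_{I,k}(s)}|\partial_z g(z,s)|^2\,y\,d\sigma(z)\,d\nu(s)
  \geq \frac{c}{2}\,h_I\,\nu(I).
  \]
  There are at least $1/h_I$ integers $k$ with $0\leq k\leq 1/h_I$.
  Summing over these $k$ and over the intervals of one generation gives
  at least $c/2$.  Summing over all generations, we obtain
  \begin{equation}
    \int_{\mathcal{C}}\ \sum_{I\ni s}\ \sum_{0\leq k\leq 1/h_I}
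    \int_{Q_{I,k}(s)}|\partial_z g(z,s)|^2\,y\,d\sigma(z)\,d\nu(s)
    =\infty.
  \label{diverge}
  \end{equation}

  We claim that the integrand with respect to $\nu$ is bounded.  Fix
  $s\in\mathcal{C}$.  Squares with the same $I$ have disjoint
  interiors.  If $J\subset I$ is $j\geq 2$ generations later than $I$,
  the monotonicity of $h(m_J,t)/t$ and (\ref{cone}) give
  \[
  h_J\leq 4\cdot 3^{-j}\,h(m_J,t_I/2)\leq 12\cdot 3^{-j}h_I.
  \]
  By (\ref{height}), the squares of $I$ and $J$ are then disjoint when
  $j\geq 4$.  So almost every $z$ lies in at most four of the squares
  in (\ref{diverge}).  The numbers $h_I$ and the slopes of the $\ell_I$
  are bounded, so all these squares lie in a set
  $|z-iF(s)|\leq C_1$, with $C_1$ independent of $s$.

  The function $u(z)=g(z+iF(s),s)$ is bounded by $A$ on $\HH$.  The
  Littlewood--Paley identity (see \cite{Ga}, Chapter VI) gives
  \[
  \int_{\HH}|u'(z)|^2\,\frac{2\Im z}{|z+i|^2}\,d\sigma
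  \leq\int_{\HH}|u'(z)|^2\log\left|\frac{z+i}{z-i}\right|d\sigma
  \leq\frac{\pi}{2}A^2.
  \]
  Hence the integrand is at most $\pi(C_1+1)^2A^2$.  This contradicts
  (\ref{diverge}).
\end{proof}

Call a convex domain \emph{good} if for all $R$ and $A$ it contains a
finite $R$-sparse set $E$ with $K(E)>A$.  This property is invariant
under complex affine automorphisms.  If (\ref{doubling}) holds, then
$\Omega_F$ is good.  Indeed, if $K(E)\leq A$ for all finite
$E\subset S_\tau$, Montel's theorem would produce the function excluded
by Proposition \ref{cantor}.

Two cases deserve mention.  For $F(w)=|w|^2$ we have $h=t^2$, and
$\Omega_F$ is the Siegel model of the ball.  For $F(w)=|\Im w|$ we have
$h=2t/\pi$, and $(z,w)\mapsto(z+w,z-w)$ maps $\Omega_F$ onto $\HH^2$.
In particular, \emph{$\HH^2$ is good}.  Under this map the sets
$\{w=s\}$, for real $s$, become balanced disks.

We treat other domains by taking limits.  Say that convex domains
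$\Omega_j$ \emph{converge} to a convex domain $\Omega'$ if each compact
subset of $\Omega'$ eventually lies in $\Omega_j$, and each point
outside $\overline{\Omega'}$ eventually lies outside
$\overline{\Omega_j}$.  Any sequence of convex domains containing a
fixed ball has a convergent subsequence: apply the Arzel\`a--Ascoli
theorem to their Minkowski functionals.

\begin{lemma}
  Suppose $\Omega_j\to\Omega'$.  Let $E\subset\Omega'$ be finite and
  $R$-sparse, with $K_{\Omega'}(E)>A$.  Then for large $j$ the set $E$
  is $R$-sparse in $\Omega_j$ and $K_{\Omega_j}(E)>A$.  In particular,
  a convex domain is good if some limit of its affine images is good.
\label{limit}
\end{lemma}

\begin{proof}
  The inequality $\|\mu-\lambda\|_\lambda>R$ says that
  $\lambda+\xi(\mu-\lambda)$ lies outside the closure of the domain for
  some $|\xi|<1/R$.  This passes from $\Omega'$ to $\Omega_j$.  If
  $K_{\Omega_j}(E)\leq A$ along a subsequence, then
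  $K_{\Omega'}(E)\leq A$ by Montel's theorem.
\end{proof}

\begin{lemma}
  Every convex domain $\Omega'$ satisfying
  \begin{equation}
    \HH\times\{0\}\subset\Omega'\subsetneq\HH\times\C
  \label{normal}
  \end{equation}
  is good.
\label{models}
\end{lemma}

\begin{proof}
  By convexity, $\Omega'$ is mapped into itself by the translations in
  $\overline{\HH}\times\{0\}$.  So $\Omega'=\Omega_F$ for a convex
  function $F\geq 0$ on a convex domain $D$ containing $0$.  A complex
  line in $\Omega'$ would have the form $\{z_0\}\times\C$, and would
  force $\Omega'=\HH\times\C$.  Thus $\Omega'$ contains no complex
  line.  After dilating $w$ we may assume $D\supset\{|w|\leq 3\}$.

  Suppose first that $F$ is affine on some disk.  Subtracting a complex
  affine function of $w$ from $z$, we may assume that $F\geq 0$ and
  that $F$ vanishes on this disk.  Let $D_0$ be the interior of the
  convex set $\{F=0\}$.  The affine images $\Omega_{jF}$ of $\Omega_F$
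  converge to $\HH\times D_0$ as $j\to\infty$.  Since there are no
  complex lines, $D_0\neq\C$.  Dilating $D_0$ about a boundary point
  touched by an inscribed disk, we obtain $\HH^2$ as a limit of affine
  images of $\HH\times D_0$.  Two applications of Lemma \ref{limit}
  show that $\Omega'$ is good.

  Now suppose $F$ is affine on no disk, so that $h>0$ by
  (\ref{poisson}).  If (\ref{doubling}) holds, we are done.  Otherwise
  there are $s_j,t_j$ with $h(s_j,t_j)/h(s_j,2t_j)\to 0$.  Let $\ell_j$
  support $F$ at $s_j$, and put
  \[
  F_j(w)=\frac{(F-\ell_j)(s_j+t_jw)}{\sqrt{h(s_j,t_j)\,h(s_j,2t_j)}}.
  \]
  The domains $\Omega_{F_j}\subset\HH\times\C$ are affine images of
  $\Omega'$.  By (\ref{poisson}), $F_j\to 0$ uniformly on
  $|w|\leq 1/2$.  The mean of $F_j$ on $|w|=2$ tends to infinity, so
  for large $j$ the domain $\Omega_{F_j}$ omits a point $(i,w_j)$ with
  $|w_j|=2$.  A subsequence therefore converges to a domain which
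  satisfies (\ref{normal}) and contains $\HH\times\{|w|<1/2\}$.  That
  domain is good by the first case, and hence so is $\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
  Choose a boundary point of $\Omega$ which is touched by an inscribed
  ball.  Take affine coordinates $(z,w,w')\in\C\times\C\times\C^{n-2}$
  in which this point is the origin and the ball has center $(i,0,0)$
  and radius one.  Then $\Im z>0$ on $\Omega$.  For $0<\rho<1$, let
  $r(\rho)$ be the largest $r$ such that $(i\rho,w,0)\in\Omega$ for all
  $|w|<r$.  Put
  \[
  \Psi_\rho(\zeta,\omega)=(\rho\zeta,\,r(\rho)\omega,\,0),
  \qquad \Omega_\rho=\Psi_\rho^{-1}(\Omega)\subset\HH\times\C.
  \]
  The convex domain $\Omega_\rho$ contains $\{i\}\times\D$ and the disk
  $\{|\zeta-i/\rho|<1/\rho\}\times\{0\}$, and hence a fixed ball about
  $(i,0)$.  It omits a point $(i,\omega)$ with $|\omega|=1$.  So along
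  some sequence $\rho\to 0$ the domains $\Omega_\rho$ converge to a
  domain $\Omega'$ satisfying (\ref{normal}).

  By Lemma \ref{models} there is a finite $R$-sparse set
  $E'\subset\Omega'$ with $K_{\Omega'}(E')>A$.  By Lemma \ref{limit} it
  has the same properties in $\Omega_\rho$, for all small $\rho$ in our
  sequence.  Let $E=\Psi_\rho(E')$.  Sparseness involves only complex
  lines through pairs of points of $E$, so $E$ is $R$-sparse in
  $\Omega$.  Composing with $\Psi_\rho$ shows that
  $K_\Omega(E)\geq K_{\Omega_\rho}(E')>A$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We first show that a point of a sparse set can be separated from the
others approximately.

\begin{lemma}
  For each $\eta>0$ there is $R=R(n,\eta)$ with the following property.
  If $\Omega\subset\C^n$ is a convex domain containing no complex line
  and $\lambda\in\Omega$, then some $f\in H^\infty(\Omega)$ satisfies
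  \[
  f(\lambda)=1,\qquad \|f\|\leq 1+\eta,\qquad
  |f(\mu)|\leq\eta \ \text{ whenever } \|\mu-\lambda\|_\lambda>R.
  \]
\label{approx}
\end{lemma}

\begin{proof}
  Take $\lambda=0$.  Let $\mathcal{P}$ be the compact set of complex
  linear functionals $\phi$ with $\Re\phi\leq 1$ on $\Omega$.  The
  separation theorem gives
  $\|v\|_0=\max_{\phi\in\mathcal{P}}|\phi(v)|$.  This is positive for
  $v\neq 0$, so $\mathcal{P}$ spans the dual space.  Choose
  $\phi_1,\dots,\phi_n\in\mathcal{P}$ whose determinant has maximal
  modulus.  By Cramer's rule, each $\phi\in\mathcal{P}$ is a
  combination of these with coefficients of modulus at most one.  Hence
  $\|v\|_0\leq\sum_j|\phi_j(v)|$.

  Since $\Re(1-\phi_j/2)\geq 1/2$ on $\Omega$, for $\gamma>0$ we may
  define
  \[
  f=\prod_{j=1}^n(1-\phi_j/2)^{-\gamma}.
  \]
  Then $f(0)=1$ and $\|f\|\leq 2^{n\gamma}$.  If $\|\mu\|_0>R>2n$, then
  $|\phi_j(\mu)|>R/n$ for some $j$, and so
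  $|f(\mu)|\leq 2^{n\gamma}(R/(2n)-1)^{-\gamma}$.  Choose first
  $\gamma$ small and then $R$ large.
\end{proof}

The next lemma removes the error $\eta$ by passing to a subset.

\begin{lemma}
  Given $A\geq 1$ and $0<\epsilon\leq 1/4$, there is
  $R=R(n,A,\epsilon)$ with the following property.  Let $\Omega$ be a
  domain inside a convex domain $\widehat{\Omega}\subset\C^n$ which
  contains no complex line.  Let $E_0\subset\Omega$ be finite and
  $R$-sparse in $\widehat{\Omega}$, with $K_\Omega(E_0)>A$.  Then some
  $E\subset E_0$ satisfies, relative to $\Omega$,
  \[
  A<K(E)\leq 3A+2, \qquad
  \delta(\lambda,E)>1-\epsilon \ \text{ for all } \lambda\in E.
  \]
\label{minimal}
\end{lemma}

\begin{proof}
  Choose $\eta>0$ with $(1-A\eta)/(1+\eta+A\eta)>1-\epsilon$, and take
  $R$ from Lemma \ref{approx}.  Let $E\subset E_0$ be minimal under
  inclusion subject to $K(E)>A$.  Fix $\lambda\in E$, and let $f$ be
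  the function given by Lemma \ref{approx} on $\widehat{\Omega}$.  By
  minimality $K(E\setminus\{\lambda\})\leq A$, so there is
  $g\in H^\infty(\Omega)$ with $g=f$ on $E\setminus\{\lambda\}$ and
  $\|g\|\leq A\eta$.  The function $f-g$ vanishes on
  $E\setminus\{\lambda\}$, has norm at most $1+\eta+A\eta$, and has
  modulus at least $1-A\eta$ at $\lambda$.  Thus
  $\delta(\lambda,E)>1-\epsilon$.

  To bound $K(E)$, interpolate the data on $E\setminus\{\lambda\}$ with
  norm at most $A$.  Then correct the value at $\lambda$ by a multiple
  of $f-g$ of norm at most $2(1+A)$.
\end{proof}

Finite sets will be joined together using functions of one variable.

\begin{lemma}
  Let $Z_1,Z_2,\dots$ be finite subsets of $\HH$.  Suppose each
  $\rho_m>0$ is sufficiently small in terms of
  $\rho_1,\dots,\rho_{m-1}$.  Then there are holomorphic functions
  $P_m$ on $\HH$ such that $|P_m|\leq 1$, $\sum_m|P_m|\leq 2$, and
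  \[
  |P_m|\geq 1-2^{-m-1} \ \text{ on } \rho_mZ_m, \qquad
  P_m=0 \ \text{ on } \rho_kZ_k \text{ for } k\neq m.
  \]
\label{glue}
\end{lemma}

\begin{proof}
  Let $b_m$ be the finite Blaschke product on $\HH$ with zeros $Z_m$,
  and put $B_m(z)=b_m(z/\rho_m)$.  Since $|b_m|\to 1$ at $0$ and at
  $\infty$, rapid decrease of the $\rho_m$ ensures that
  $|B_k|\geq 1-2^{-k-m-2}$ on $\rho_mZ_m$ for all $k\neq m$.  So there
  is a Blaschke product $\Pi_m$ with $|\Pi_m|=\prod_{k\neq m}|B_k|$,
  and $|\Pi_m|\geq 1-2^{-m-2}$ on $\rho_mZ_m$.

  Next let
  \[
  q_m(\zeta)=\frac{\zeta}{\zeta+i/N_m}\cdot\frac{iN_m}{\zeta+iN_m},
  \]
  with $N_m$ so large that $|q_m|\geq 1-2^{-m-2}$ on $Z_m$.  This
  function is bounded by one on $\HH$ and tends to zero at $0$ and at
  $\infty$.  Rapid decrease of the $\rho_m$ therefore also makes the
  sets $\{z:|q_m(z/\rho_m)|>2^{-m}\}$ disjoint.  Take
  $P_m(z)=\Pi_m(z)\,q_m(z/\rho_m)$.
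\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
  Let $\widehat{\Omega}$ be the convex hull of $\Omega$.  We claim that
  there is an affine function $z:\Omega\to\HH$ with the following
  property.
  \begin{itemize}
  \item[$(*)$] Given $R$ and $A$, there is a finite set $Z\subset\HH$
    such that, for arbitrarily small $\rho>0$, some finite set
    $E_0\subset\Omega$ is $R$-sparse in $\widehat{\Omega}$ and
    satisfies $K_\Omega(E_0)>A$ and $z(E_0)\subset\rho Z$.
  \end{itemize}
  For convex $\Omega$, this is what the proof of Theorem \ref{thm4}
  provides, with $E_0=\Psi_\rho(E')$.

  If $\Omega$ has $C^2$ boundary, take as the origin a boundary point
  farthest from some fixed point.  Then $\Omega$ lies between two balls
  tangent at the origin, so its boundary is strictly convex nearby.
  The tangent hyperplanes at nearby boundary points support all of
  $\Omega$.  They support the part near the origin by local convexity,
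  and the rest because it is bounded and at positive distance from the
  tangent hyperplane at the origin.  Thus $\Omega$ and
  $\widehat{\Omega}$ agree near the origin.  Run the proof of Theorem
  \ref{thm4} for $\widehat{\Omega}$ at this point.  The outer ball
  forces $r(\rho)\to 0$, so each compact subset of $\Omega'$ is
  eventually mapped by $\Psi_\rho$ into $\Omega$ itself.  The normal
  families argument of Lemma \ref{limit} then gives
  $K_\Omega(\Psi_\rho(E'))>A$ for small $\rho$ in our sequence.  This
  proves $(*)$.

  Let $\epsilon_m\to 0$, with $0<\epsilon_m\leq 1/4$.  Apply $(*)$ with
  $A=m$ and $R=R(n,m,\epsilon_m)$, obtaining sets $Z_m$.  Choose the
  scales $\rho_m$ successively, among those allowed by $(*)$, so small
  that Lemma \ref{glue} applies.  Lemma \ref{minimal} gives finite sets
  $E_m\subset\Omega$ with $z(E_m)\subset\rho_mZ_m$ and
  \begin{equation}
    m<K(E_m)\leq 3m+2,\qquad
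    \delta(\lambda,E_m)>1-\epsilon_m \quad (\lambda\in E_m).
  \label{blocks}
  \end{equation}
  These sets are disjoint.  Let $S$ be their union.  Then
  $K(S)\geq K(E_m)>m$ for every $m$, so $S$ is not interpolating.  On
  the other hand, multiplication by $P_m(z)$ shows that
  \[
  \delta(\lambda,S)\geq(1-\epsilon_m)(1-2^{-m-1})
  \qquad (\lambda\in E_m).
  \]
  This exceeds $1/2$ and tends to one as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
  We first claim that for each $k$ there is $\epsilon(k)>0$ with the
  following property.  If $\delta(\lambda,E)>1-\epsilon(k)$ for all
  $\lambda\in E$, then every $a:E\to\overline{\D}$ supported on at most
  $k$ points has an extension of norm at most $6$.

  To see this, consider on $\D$ the functions
  \[
  v(\zeta)=(1-\zeta)^\gamma, \qquad
  u(\zeta)=\zeta\left(\frac{1+\zeta}{2}\right)^N.
  \]
  Choose $\gamma>0$ with $2^\gamma\leq 1+1/(2k)$.  Then choose $N$ so
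  that $|u|\leq 1/(2k)$ wherever $|v|\geq 1/k$.  This gives
  $|u|+|v|\leq 1+1/k$.  Finally choose $\epsilon(k)$ so that
  $u\geq 1/2$ on $(1-\epsilon(k),1)$.  List the support of $a$ as
  $\lambda_1,\lambda_2,\dots$, and take $f_j:\Omega\to\D$ vanishing on
  $E\setminus\{\lambda_j\}$ with $f_j(\lambda_j)>1-\epsilon(k)$.  Since
  $u(0)=0$ and $v(0)=1$, the function
  \[
  \sum_j \frac{a(\lambda_j)}{u(f_j(\lambda_j))}\,u(f_j)
  \prod_{i<j}v(f_i)
  \]
  extends $a$.  By induction on the number of terms, its modulus is at
  most $2(1+1/k)^k<6$.  This proves the claim.

  Choose $k_m$ with $(3m+2)\theta_{k_m}\leq 1$, and carry out the proof
  of Theorem \ref{thm1} with $\epsilon_m\leq\epsilon(k_m)$.  Let $a$ be
  as in the statement.  On $E_m$ it is the sum of a function supported
  on at most $k_m$ points and a function bounded by $\theta_{k_m}$.
  Also $|P_m(z)|\geq 3/4$ on $E_m$.  By the claim and (\ref{blocks}),
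  the function $a/P_m(z)$ on $E_m$ has an extension $g_m$ with
  $\|g_m\|\leq\frac43(6+1)$.  Then $\sum_m g_mP_m(z)$ is a bounded
  holomorphic extension of $a$.

  For the last assertion take $\theta_k=1/\log(k+2)$.  Every element of
  $\ell^p(S)$, $p<\infty$, has a nonzero multiple which satisfies the
  hypothesis.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

Restriction to $\D^2\times\{0\}$ maps $H^p(\D^n)$ contractively onto
$H^p(\D^2)$ for $1\leq p\leq\infty$, with an isometric right inverse.
So it is enough to treat $n=2$.

We repeat the construction directly in $\HH^2$, using Proposition
\ref{cantor} with $F(w)=|\Im w|$.  In the coordinates $(z+w,z-w)$, each
point of $S_\tau$ has the form $\lambda=(x_1+iy,x_2+iy)$.  Attach to it
the square
\[
\Delta_\lambda=[x_1-y,x_1+y]\times[x_2-y,x_2+y].
\]
If $\Delta_\lambda$ meets $\Delta_\mu$ and is at least as large, then
$\|\mu-\lambda\|_\lambda\leq 3$.  So the squares of a $3$-sparse set
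are disjoint.

Lemma \ref{minimal} now gives finite sets $E_m\subset\HH^2$ which
satisfy (\ref{blocks}) and have disjoint squares.  Real translations
and dilations are automorphisms of $\HH^2$.  Translate each $E_m$ so
that its squares miss the origin, and then dilate it by $\rho_m$.  If
the $\rho_m$ decrease fast enough, then Lemma \ref{glue} applies to the
function $z$, and the squares of all the sets are disjoint and lie in
$[-1,1]^2$.  As before, the union satisfies the conclusion of Theorem
\ref{thm1}.  Let $S$ be its image in $\D^2$ under the Cayley transform.

The squares become disjoint subsets of the torus, of measure comparable
to $d_\lambda$.  Each $\lambda$ lies in a product of Stolz angles of
fixed aperture at every point of its square.  Write $P[\phi]$ for the
Poisson integral.  The nontangential maximal theorem on the bidisk (see
\cite{Zy}, Chapter XVII) gives
\begin{equation}
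  \sum_{\lambda\in S}d_\lambda\,|P[\phi](\lambda)|^q
  \leq C_q\|\phi\|_{L^q}^q \qquad (1<q<\infty).
\label{carleson}
\end{equation}
For $g\in H^p(\D^2)$ we have $|g|^{p/2}\leq P[|g|^{p/2}]$.  So
(\ref{carleson}) with $q=2$ shows that
$\sum d_\lambda|g(\lambda)|^p<\infty$.

For the reverse inclusion, choose $f_\lambda$ of norm at most $2$ which
equals one at $\lambda$ and vanishes on the rest of $S$.  For
$\lambda=(\alpha_1,\alpha_2)$, put
\[
\kappa_\lambda(z_1,z_2)=\prod_{i=1}^2
\left(\frac{1-|\alpha_i|^2}{1-\bar{\alpha}_iz_i}\right)^2.
\]
Then $\kappa_\lambda(\lambda)=1$, and on the torus $|\kappa_\lambda|$
is $d_\lambda$ times the Poisson kernel of $\lambda$.  If $a$ has
finite support, then $g=\sum a(\lambda)f_\lambda\kappa_\lambda$ extends
$a$.  For $\phi\geq 0$ and $1/p+1/q=1$, H\"older's inequality and
(\ref{carleson}) give
\[
\int|g|\,\phi\leq 2\sum_\lambda d_\lambda|a(\lambda)|\,P[\phi](\lambda)
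\leq C\Big(\sum_\lambda d_\lambda|a(\lambda)|^p\Big)^{1/p}
\|\phi\|_{L^q}.
\]
When $p=1$ we use $P[\phi]\leq\|\phi\|_{L^\infty}$ instead.  Thus
$\|g\|_{H^p}^p\leq C^p\sum d_\lambda|a(\lambda)|^p$, and general data
follow by taking limits. \qed

\section{An Example and Some Questions}

\subsection{Example: strong separation without the Carleson measure
  condition}

On the bidisk there is a second reason why strong separation does not
imply interpolation, and it leads to an explicit example.  It uses many
tilings of the torus by rectangles of incomparable shapes.  Such
configurations are familiar from Carleson's counterexample \cite{Ca2},
and from the work of Chalmoukis and Dayan \cite{CD} on interpolation in
the Hardy spaces of the polydisk.

Let $N_k=100^k$, and let $T_k$ be the zero set of the Blaschke product
\[
B_k(z)=\frac{z^{N_k}-1/2}{1-z^{N_k}/2}.
\]
For $\alpha\in T_k$ and $l<k$ we have
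\begin{gather*}
|B_l(\alpha)|\geq 1-3(1-|\alpha|^{N_l})\geq 1-3\cdot 100^{l-k},\\
(1-|\alpha|^2)|B_k'(\alpha)|
=\tfrac23N_k(|\alpha|^{-1}-|\alpha|)\geq\tfrac43\log 2.
\end{gather*}
So the Blaschke product $\beta_\alpha$ with zeros
$(T_1\cup\dots\cup T_k)\setminus\{\alpha\}$ satisfies
$|\beta_\alpha(\alpha)|>0.89$.  Define
\[
E_m=\bigcup_{k=1}^m T_k\times T_{m+1-k}.
\]
If $\lambda=(\alpha,\alpha')\in E_m$, then
$\beta_\alpha(z_1)\beta_{\alpha'}(z_2)$ vanishes at every other point
of $E_m$.  Hence $\delta(\lambda,E_m)>3/4$.  However,
$\sum_{\alpha\in T_k}(1-|\alpha|^2)\geq 1$, and so
$\sum_{\lambda\in E_m}d_\lambda\geq m$.  Testing on $g=1$, we see that
the best constant in
\[
\sum_{\lambda\in E_m}d_\lambda|g(\lambda)|^2\leq C\|g\|_{H^2}^2
\]
is at least $m$.  This constant is invariant under automorphisms.  We
may therefore move the sets $E_m$ by automorphisms of the first
variable and join them by Lemma \ref{glue}.  The result is a strongly
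separated sequence which violates the Carleson measure condition, and
so is not interpolating.

\subsection{Questions}

Our results rule out one description of interpolating sequences, but do
not supply another.  The sets $S_\tau$ show that a geometric
description would have to detect families of analytic disks which
contain no point of the sequence and whose boundaries fill a set of
measure zero.

We do not know whether there is any bounded domain in $\C^n$,
$n\geq 2$, on which every strongly separated sequence is interpolating.
Our method also does not decide whether, for a fixed $1<p<\infty$, the
$H^p$ analogue of strong separation implies $H^p$ interpolation on the
ball.

\end{document}
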